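\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\D}{\mathrm D}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Sy}{\mathcal S}
\newcommand{\q}{\mathsf q}
\newcommand{\dl}{\mathsf d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}

\title{\textbf{A Calabi--Bernstein theorem for\\ asymptotically Minkowskian spacetimes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

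\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the ends of all maximal Cauchy hypersurfaces in asymptotically Minkowskian spacetimes. Gravitational radiation is allowed, and no symmetry, growth condition or gradient bound is assumed. Each end approaches a universal model labelled by a velocity and a time shift, and under the timelike convergence condition these labels determine the hypersurface. In spacetime dimension at least five, every maximal Cauchy hypersurface is asymptotically flat. In dimension four, positive mass allows exactly one further type of end, which is self-similar and has the speed of light. For positive mass and in the absence of horizons, the entire maximal hypersurfaces through a point correspond bijectively to the \emph{closed} unit ball of velocities. This applies to every non-flat vacuum spacetime of Lindblad and Rodnianski.
\end{abstract}

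\tableofcontents

\section{Introduction}

A spacelike hypersurface of a Lorentzian manifold is \emph{maximal} when it is a critical point of the area, so that its mean curvature $H$ is zero. Such hypersurfaces give the gauge in which Christodoulou--Klainerman \cite{CK} proved the stability of Minkowski space. Their existence theory was built by Bartnik--Simon \cite{BS} in the flat case and by Gerhardt \cite{Ge} and Bartnik \cite{Ba84,Ba88} in general. In asymptotically flat spacetimes, maximal slices with prescribed behaviour at infinity were constructed in \cite{Ba84} and by Bartnik--Chru\'sciel--\'O Murchadha \cite{BCO}; see also \cite{CW} for stationary black holes and \cite{ChWu} for a recent construction by mean curvature flow. The uniqueness statements of this theory compare hypersurfaces whose asymptotics are known beforehand.

In Minkowski space no such knowledge is needed. Calabi \cite{Ca} and Cheng--Yau \cite{CY} showed that the only entire maximal hypersurfaces are the planes $t=b\cdot x+c$ with $|b|<1$, so the equation $H=0$ alone singles out the inertial observers. Ecker \cite{Ec} extended this to weakly spacelike maximizers, and Hong--Yuan \cite{HY} proved that solutions on exterior domains are asymptotically planar. Bartnik \cite{Ba89} asked for a version of the theorem in asymptotically flat spacetimes. With this problem in view, Cogo \cite{Co} recently constructed an entire maximal hypersurface of the extended Schwarzschild spacetime for every boost parameter $|b|<1$.

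The obstacle to a classification is that a maximal hypersurface might approach the light cone at infinity. There the equation degenerates, and neither the mass nor the radiation can be treated as a perturbation. We carry out the classification in this work. In spacetime dimension at least five the boosted ends are the only ones. In dimension four the list has to be completed by ends which move at the speed of light.

\subsection{Outline of the results}

Let $\eta$ be the Minkowski metric on $\R^{1+n}$. We put $r=|x|$, $\omega=x/r$ and $\dl=1+|r-|t||$, and write $\Omega$ for any rotation field. On the half-space $\pm t\ge0$ we set $L=\partial_t\pm\partial_r$.

\begin{definition}\label{def}
Let $n\ge3$ and $m\ge0$, with $m=0$ if $n\ge4$. An \emph{end} is a region
\[
\E=\{r>R_0,\ |t|<r+a\log r-a'\},\qquad a\ge2m,\quad a'\in\R,
\]
with a smooth metric $\g=\eta+\frac{2m}{r}(dt^2+dx^2)+h$ such that, for some $0<\epsilon<\frac14$, all $i+j+k\le5$ and $Z\in\{L,\Omega/r\}$,
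\begin{equation}\label{decay}
r^i\dl^j|L^i\partial_t^j\Omega^kh_{\mu\nu}|\le Cr^{-\epsilon}(r\dl)^{-1/2},\qquad
r^i\dl^j|L^i\partial_t^j\Omega^k[h(L,Z)]|\le Cr^{-1-\epsilon}.
\end{equation}
A globally hyperbolic spacetime is \emph{asymptotically Minkowskian} if it contains finitely many disjoint ends whose complement lies in $J(K)=J^+(K)\cup J^-(K)$ for a compact set $K$, and if some Cauchy hypersurface consists, outside a compact set, of their slices $\{t=0\}$.
\end{definition}

Only a neighbourhood of spatial infinity is constrained, and black holes are allowed. For $n\ge4$ the ADM mass is part of $h$, and $\partial^kh=O(r^{-1-\epsilon-k})$ is sufficient. For $n=3$, \eqref{decay} is a weak form of the decay of radiating vacuum solutions in harmonic gauge \cite{LR,Li}; see \cite{Hi} for the exterior of large data. The definition also covers Kerr and the developments of data which are Kerr outside a compact set, a dense class by \cite{CS}.

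The model ends are as follows. Write $b=|b|e$ and $x=ze+x'$ with $x'\perp e$. Put $U_0=0$ and
\begin{align}
U_b&=b\cdot x+m\frac{1+|b|^2}{|b|}\Big(\arsinh\frac{z}{|x'|}-\arsinh\frac{\sqrt{1-|b|^2}\,z}{|x'|}\Big)&&\text{if }0<|b|<1,\label{Ub}\\
U_e&=z+2m\arsinh\frac{z}{|x'|}-m\sgn(z)\int_{|x'|^2/(8m|z|)}^\infty\frac{1-f(\tau)}{\tau}\,d\tau&&\text{if }|b|=1,\ m>0.\label{Ue}
\end{align}
Here $f$ is the solution, analytic at $\tau=0$, of
\begin{equation}\label{ode}
(1+\tau)f'=1-f+\frac{f^3}{8\tau^2},\qquad f(0)=0.
\end{equation}

\begin{theorem}[\textbf{Main Theorem}]\label{main}
Let $M$ be a maximal Cauchy hypersurface of an asymptotically Minkowskian spacetime.
\begin{enumerate}
\item[(i)] Far out in each end, $M$ is a graph $t=U(x)$. There are a unique \emph{velocity} $b$ with $|b|\le1$ and a unique \emph{shift} $c\in\R$ such that, for some $\alpha>0$,
\[
U=U_b+c+O(r^{-\alpha}).
\]
\item[(ii)] If $|b|<1$, the expansion can be differentiated twice, so this end of $M$ is asymptotically flat. This is always the case when $m=0$, and in particular when $n\ge4$. If $|b|=1$, the end is complete but not asymptotically flat: its second fundamental form is not $o(1/\mathrm{dist})$.
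\item[(iii)] Assume the timelike convergence condition, $\mathrm{Ric}(v,v)\ge0$ for timelike $v$. Then $M$ is determined by the velocities and shifts of its ends.
\end{enumerate}
\end{theorem}

Existence requires information about the interior of the spacetime, and we prove it only in the absence of horizons. In that case every velocity occurs.

\begin{theorem}[\textbf{Entire maximal hypersurfaces}]\label{global}
Let $\g$ be a null geodesically complete metric on $\R^{1+3}$ which satisfies the timelike convergence condition, with $\partial_t$ timelike and $t$ a Cauchy time function. Suppose that $\g$ has an end with $a>2m>0$ in these coordinates, and that for every point $\mathrm p$ there is a constant $C_{\mathrm p}$ with
\begin{equation}\label{nohor}
I^\pm(\mathrm p)\supset\{\pm t>r+2m\log(1+r)+C_{\mathrm p}\}.
\end{equation}
Then every entire maximal graph is a Cauchy hypersurface. For every point $\mathrm p$ and every $b$ with $|b|\le1$, exactly one of them contains $\mathrm p$ and has velocity $b$. Those with a fixed velocity foliate the spacetime.
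\end{theorem}

\begin{corollary}\label{cor}
The conclusions of Theorem \ref{global} hold in every non-flat vacuum spacetime constructed by Lindblad--Rodnianski \cite{LR} from smooth small data. In their class, Minkowski space is therefore the only spacetime in which all maximal Cauchy hypersurfaces are asymptotically flat.
\end{corollary}

The proof is organized around one quantity. Light needs at least the time $2S+2m\log S-C$ to travel through the end between antipodal points of the sphere $r=S$. This is the logarithmic delay exploited by Penrose--Sorkin--Woolgar \cite{PSW}. The \emph{defect} $\T(S)$ measures how far $M$ is from saturating this bound, and it selects a boost and a dilation under which $M$ does not degenerate. When $\T$ is large, the limit spacetime is flat, and the Calabi--Bernstein theorem forces $\T(2S)\approx2\T(S)$. Asymptotic flatness follows from this. When $\T$ stays bounded, the limit is the impulsive wave of Aichelburg--Sexl \cite{AS}, in which we prove a Liouville theorem.

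Both limits are singular along the world line of the source, and no gradient bound is available when we pass to them. We use instead an integral comparison principle. Its weight combines the test function of \cite[Theorem 5.3]{Ba84}, also used in \cite{Co}, with the ghost weight of Alinhac \cite{Al}, which absorbs the radiation.

\medskip\noindent\textbf{Structure of the work.}
Section \ref{s2} collects preliminary results and Section \ref{s3} constructs the models. The comparison principle is proved in Section \ref{s4} and the ends are classified in Section \ref{s5}. Section \ref{s6} contains the existence argument and the proofs of the main results. The computations on the metric near a light-speed end are in Appendix \ref{app}.

\section{Setup and preliminary results}\label{s2}

\subsection{Maximal hypersurfaces}

We take $H$ to be the divergence of the future unit normal. Two results of Bartnik \cite[Theorems 4.1 and 3.8]{Ba88} will be used, in globally hyperbolic spacetimes.
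\begin{enumerate}
\item[(B1)] Suppose a compact achronal hypersurface has acausal boundary $\Gamma$ and relatively compact domain of dependence. Then it can be deformed in that domain, keeping $\Gamma$ fixed, to an achronal hypersurface which is smooth, spacelike and maximal away from $\Gamma$.
\item[(B2)] A locally uniformly convergent sequence of achronal maximal graphs converges smoothly to a spacelike limit, except along null geodesics which lie in the limit and have no endpoint in its interior.
\end{enumerate}
The next lemma is the uniqueness argument of Brill--Flaherty \cite{BF}. It applies to Cauchy hypersurfaces, and to compact achronal hypersurfaces with a common boundary.

\begin{lemma}\label{BF}
Assume the timelike convergence condition. Let $M_1,M_2$ be maximal, with $M_1$ connected. Suppose that the Lorentzian distance $d(M_2,\cdot)$ is continuous on $M_1$ and, where positive, is realized at an interior point of $M_2$. If it attains a positive maximum on $M_1$, it is constant.
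\end{lemma}

\begin{proof}
Let $2\delta$ be the maximum. Near the midpoint of a maximizing geodesic, the future parallel of $M_2$ and the past parallel of $M_1$ at distance $\delta$ are smooth. They touch, and the first lies to the future of the second. By the Raychaudhuri equation the first has $H\le0$ and the second $H\ge0$, so they coincide by the strong maximum principle. The set of maximum points is therefore open and closed.
\end{proof}

\begin{lemma}\label{flat}
Let $u$ be $1$-Lipschitz on $\R^n$. Suppose that, in Minkowski space, no smooth spacelike graph with $H<0$ touches $u$ locally from above, and none with $H>0$ from below. Then $u$ is affine.
\end{lemma}

\begin{proof}
On a ball, let $u_k^\pm$ solve $H=\mp1/k$ with boundary values $(1-1/k)u$. By \cite[Sections 1 and 4]{BS}, these functions are smooth and spacelike in the interior, and they converge uniformly to the area maximizer with boundary values $u$. The function $u-u_k^+$ has no interior maximum and $u-u_k^-$ has no interior minimum. Hence $u$ maximizes area in every ball. Entire maximizers are affine \cite{CY,Ec}.
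\end{proof}

\begin{lemma}\label{lip}
Let $\g_j\to\eta$ in $C^1((-1,1)\times B_2)$, and let $u_j$ be $\g_j$-maximal graphs over $B_2$ with $u_j\to0$ uniformly. Then $\D u_j(0)\to0$.
\end{lemma}

\begin{proof}
We double the variables as in Ishii--Lions \cite{IL}. Write $u=u_j$ and $\theta=\|\g_j-\eta\|_{C^1}+2\sup|u|+1/j$, and note that $|\D u|\le2$. Where $|\D u|\le\frac12$, the equation reads $a^{ik}(x,u,\D u)u_{ik}=O(\theta)$. The matrix $a$ is uniformly elliptic, Lipschitz in $\D u$, and $C\theta$-Lipschitz in $(x,u)$. Fix $0<\delta<\frac14$. With $d=|x-\bar x|$, suppose that
\[
u(x)-u(\bar x)-\delta(d-d^2/8)-\theta(|x|^2+|\bar x|^2)
\]
has a positive maximum on $\overline B_1\times\overline B_1$. The maximum point is interior, $d>0$, and $\theta(|x|^2+|\bar x|^2)\le2d$. So the two gradients have length at most $\delta+2\theta$ and differ by at most $4\sqrt{\theta d}$. The square roots $\Sigma,\bar\Sigma$ of $a$ at the two points then differ by $O(\sqrt{\theta d})$.

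Choose an orthonormal basis $v_i$ with $(\Sigma+\bar\Sigma)v_1$ parallel to $x-\bar x$. Add the second derivatives in the directions $(\Sigma v_1,-\bar\Sigma v_1)$ and $(\Sigma v_i,\bar\Sigma v_i)$, $i\ge2$. The Hessian of $d-d^2/8$ equals $-\frac14$ radially and is at most $1/d$, so $c\delta\le C\theta$. This fails for large $j$. The function is thus nonpositive, and $\bar x=0$, $x\to0$ gives $|\D u(0)|\le\delta$.
\end{proof}

\begin{lemma}\label{linear}
Let $u=O(\log|\xi|)$ be a weak solution of $\dv(a\nabla u+E)=E_0$ near infinity in $\R^3$, with $a$ symmetric, bounded and uniformly elliptic. Let $0<\alpha<1$. Suppose that the $L^4$ mean of $RE$ and the $L^2$ mean of $R^2E_0$ over $\{R<|\xi|<2R\}$ are $O(R^{-\alpha})$. Then $u=c+O(|\xi|^{-\alpha})$.
\end{lemma}

\begin{proof}
After a cut-off the equation holds on $\R^3$. Let $u_k$ be the finite energy solution whose data are those of $u$ restricted to the $k$-th dyadic annulus. The local maximum estimate and the Green function bounds of \cite{LSW} give $|u_k|\le C2^{-k\alpha}\min(1,2^k/|\xi|)$. Hence $\sum u_k=O(|\xi|^{-\alpha})$. The remainder is an entire solution of the homogeneous equation with logarithmic growth, and so is constant \cite{Mo}.
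\end{proof}

\subsection{Asymptotically Minkowskian ends}

\begin{lemma}\label{graph}
Outside a compact set, a spacelike Cauchy hypersurface $M$ of an asymptotically Minkowskian spacetime consists of one graph $t=U(x)$ in each end, and $r+2m\log r-|U|\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{decay}, the radial curves $\pm t=r+2m\log r-Cr^{-\epsilon}-k$ are timelike for large $C$ and $r$. So for every $k$ the set $\E\cap\{|t|\ge r+2m\log r-k\}$ lies in $J(K')$ for a compact $K'$, and $M\cap J(K')$ is compact. Over $\{r>R\}$, with $R$ large, the projection of $M\cap\E$ along $\partial_t$ is therefore a proper injective local diffeomorphism.

It remains to exclude that $M\cap\E$ is relatively compact. If it were, choose a point of $\E\cap\{t=0\}$ which is not causally related to the compact set $K\cup\overline{M\cap\E}\cup(M\cap J(K))$. A causal curve from this point to $M$ must leave $\E$, so it meets $J(K)$. One of its endpoints then lies in $J(K)$, which is a contradiction.
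\end{proof}

For a slope $p\in\R^n$ we put
\[
Q=-\g^{-1}(dt-p\cdot dx,dt-p\cdot dx),\quad J=|\det\g|^{1/2},\quad F=J\sqrt Q,\quad \mathsf a=-\tfrac12Q_p,\quad \A=\frac{J\mathsf a}{\sqrt Q}.
\]
A graph is spacelike when $Q>0$ at $p=\D U$, and then $|p|\le2$ for large $r$. Its area is $\int F\,dx$, so it is maximal when
\begin{equation}\label{EL}
\dv\A=-F_t .
\end{equation}
We compare $Q$ with the corresponding form for a medium of refractive index $\nu$. On $\pm t\ge0$ set
\[
\nu=1+\frac{2m}r,\qquad q(p)=\nu^2-|p|^2,\qquad \beta=r^{-\epsilon}(r\dl)^{-1/2},\qquad G(p)=r^{-1-\epsilon}+\beta|p\mp\omega|^2 .
\]
Note that $cr^{-1-\epsilon}\le\beta\le r^{-1/2-\epsilon}$. For $|p|\le2$ we have
\begin{equation}\label{Qq}
Q=(1+O(r^{-1/2}))q+O(G),\quad |Q_t|\le C(\beta|Q|+G),\quad J=1+O(r^{-1/2}),\quad |J_t|\le C\beta .
\end{equation}
Indeed, $Q=(1-2m/r)q+h(k,k)+O(r^{-1-\epsilon})$ with $k=(1,p)$. Split $k$ into $L$, a part tangent to the sphere, and $(p\cdot\omega\mp1)\partial_r$. Then apply \eqref{decay} to $h$ and $\partial_th$, using
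\begin{equation}\label{pr}
2(1\mp p\cdot\omega)=|p\mp\omega|^2+q+O(1/r).
\end{equation}
Since $Q$ is quadratic in $p$, for large $r$ we also have
\begin{equation}\label{taylor}
2\mathsf a(p)\cdot(p-p')\ge Q(p')-Q(p)+\tfrac12|p-p'|^2 .
\end{equation}

\section{Model hypersurfaces in the ends}\label{s3}

\noindent\textbf{Subluminal models.}
Let $|b|<1$, $\gamma=(1-|b|^2)^{-1/2}$ and $\Delta_b=\Delta+\gamma^2(b\cdot\D)^2$. In a cone $|t|\le\theta r$ with $\theta<1$ we have $\partial^kh=O(r^{-1-\epsilon-k})$. Up to terms of that order,
\[
\A=p\,\big(1-|p|^2+\tfrac{2m}r(1+|p|^2)\big)^{-1/2}
\]
for $p$ near $b$. The function $\arsinh(z/|x'|)$ on $\R^3$ is harmonic off the axis and has $z$-derivative $1/r$. Hence $\Delta_bU_b=\gamma^2m(1+|b|^2)\,b\cdot\D(1/r)$. The singularities on the axis cancel in \eqref{Ub}, so $U_b-b\cdot x$ is smooth for $x\ne0$ and homogeneous of degree zero. (The correction term of \cite[Proposition 3.1]{Co} can thus be taken bounded.) For a graph in the cone with $\D U$ near $b$, we obtain
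\begin{equation}\label{Hb}
\gamma^{-1}H=\Delta_b(U-U_b)+O\big((|\D U-b|+r^{-1})|\D^2U|+r^{-2}|\D U-b|+r^{-2-\epsilon}\big).
\end{equation}

\noindent\textbf{The light-speed model.}
For $\kappa\ge0$ and $P=(P_s,P_y)\in\R\times\R^{n-1}$ let
\begin{equation}\label{qB}
\q(P)=2P_s-\kappa P_s^2-|P_y|^2,\qquad \B(P)=\nabla_P\sqrt{\q}=\q^{-1/2}(1-\kappa P_s,-P_y).
\end{equation}
Consider the flat metric $2\,ds\,dv-\kappa\,dv^2+dy^2$, with $-\partial_v$ future directed. A graph $v=W(s,y)$ is spacelike when $\q(\nabla W)>0$, and then $H=\dv\B(\nabla W)$. For $\kappa=0$ the equation $H=0$ is the elliptic counterpart of the light-cone reduction of Bordemann--Hoppe \cite{BH}.

Now let $\kappa=0$, $n=3$ and $m>0$. Define the parabolic radius $\varrho$ by $z^2/\varrho^4+|x'|^2/\varrho^2=1$, so that $\varrho^2\asymp|z|+|x'|^2$. We write \eqref{Ue} as
\[
U_e=z+2m\sgn(z)\log(|z|+r)-W_* .
\]

\begin{lemma}\label{model}
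The solution $f$ of \eqref{ode} exists on $[0,\infty)$. The function $W_*$ is odd in $z$, is smooth on $\{\pm z\ge0\}\setminus\{0\}$, and satisfies $W_*(l^2z,lx')=W_*(z,x')\pm2m\log l$ there. Its one-sided gradient has $\q(\nabla W_*)\asymp\varrho^{-2}$, and $\dv\B(\nabla W_*)=0$ on $\R^3$ in the sense of distributions.
\end{lemma}

\begin{proof}
For $\phi=f/\tau$ the equation is $\tau(1+\tau)\phi'=1-\phi-2\tau\phi+\tau\phi^3/8$. This is a Briot--Bouquet equation with exponent $-1$. It has a unique analytic solution near $0$, with $\phi(0)=1$ and $\phi'(0)=-\frac{15}{16}$. For $\tau>0$ the right side is positive at $\phi=0$ and negative at $\phi=1$. So $0<\phi<1$ and the solution is global.

For $\Theta=1-f-f^2/(4\tau)$, equation \eqref{ode} is equivalent to
\begin{equation}\label{Theta}
(2\tau+f)\Theta'=-2(1-f')\Theta .
\end{equation}
Since $\Theta(0)=1$, we get $\Theta>0$ and $f<1$. In the variable $\upsilon=1/\tau$, the function $k=(1+\tau)(1-f)$ solves $dk/d\upsilon=f^3/8$ with $f=1-\upsilon k/(1+\upsilon)$. So $f$ is smooth at $\upsilon=0$ and equals $1$ there. By \eqref{Theta}, $(\log\tau\Theta)'=O(\tau^{-2})$, and $\tau\Theta$ has a positive limit.

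For $z>0$ and $\tau=|x'|^2/(8mz)$ we have $W_*=2m\log|x'|+m\int_\tau^\infty(1-f)\,d\tau/\tau$. This is smooth up to $z=0$. Near the axis it is $m\log z$ plus a smooth function of $\tau$. Moreover
\[
\partial_zW_*=\frac{m(1-f)}z,\qquad \nabla_{x'}W_*=\frac{2mf\,x'}{|x'|^2},\qquad \q(\nabla W_*)=\frac{2m\Theta}z=\frac{16m^2\tau\Theta}{|x'|^2}.
\]
With $\mu=\q^{-1/2}$, the equation $\partial_z\mu=\dv_{x'}(\mu\nabla_{x'}W_*)$ reads $(2\tau+f)\,\partial_\tau\log\mu=1-f'$, which is \eqref{Theta}. The normal component $\mu$ of $\B$ is even in $z$, hence continuous across $z=0$. Finally, $\B$ is bounded near the origin, so no source is concentrated there.
\end{proof}

It follows that $U_e$ is $C^1$ for $x\ne0$ and that, for large $r$,
\begin{equation}\label{DUe}
\partial_zU_e=\nu-\partial_zW_*,\quad \nabla_{x'}U_e=-\nabla_{x'}W_*+O(|x'|/r^2),\quad q(\D U_e)=\q(\nabla W_*)+O(r^{-2}).
\end{equation}
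Since $c\sqrt r\le\varrho\le Cr$, all the models satisfy
\begin{equation}\label{size}
U_b=b\cdot x+O(\log r),\qquad |U_b|\le r+m\log r+C .
\end{equation}

\section{Time functions and a comparison principle}\label{s4}

\subsection{A weight adapted to the radiation}

We call a slope $p'$ \emph{admissible} if $q(p')\ge-r^{-1-\epsilon}$, and a function admissible if its gradient is. The models are admissible for large $r$. For large constants $\Lambda$ and $R$, set $\chi=\Lambda\chi_1+\Lambda^2\chi_0$, where
\[
\chi_1=\frac{\varphi(t-r)+\varphi(t+r)}{r^{1/2+\epsilon}},\qquad \varphi(u)=\int_0^u\frac{d\tau}{(1+\tau^2)^{1/4}},\qquad \chi_0=\int_0^t\frac{d\tau}{(R^2+\tau^2)^{(1+\epsilon)/2}} .
\]
In $\E\cap\{r\ge R\}$ we have $|\chi_1|\le Cr^{-\epsilon}$ and $|\chi_0|\le CR^{-\epsilon}$. We write $\D\chi=\chi_x+\chi_tp$ for the gradient along a graph of slope $p$.

\begin{lemma}\label{weight}
There are $\Lambda$ and $R_1$ such that the following hold in $\E\cap\{r\ge R\}$, with constants independent of $R\ge R_1$.
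\begin{enumerate}
\item[(a)] If $Q=Q(p)\ge0$ and $p'$ is admissible, then
\[
2\mathsf a\cdot(p-p'+\D\chi)\ge(1-Cr^{-1/2})\,q(p')_+-(1+Cr^{-1/2})\,Q+G(p).
\]
For admissible $V\in C^1$, the function $t+\chi-V$ increases strictly along future causal curves.
\end{enumerate}
Moreover, every maximal graph $U$ over $\{R\le r<\bar S\}$, $\bar S\le\infty$, satisfies:
\begin{enumerate}
\item[(b)] $\pm\dv(e^{\pm\chi}\A)\ge-C\beta\sqrt Q$, for both signs;
\item[(c)] $|\D(U-\Lambda\chi_1)|\le\nu+Cr^{-1-\epsilon}$;
\item[(d)] $\int_{\{|x'|<\rho\}}(G+\beta\sqrt Q)\,dx\le C\rho^{\,n-1-\epsilon/2}$, for every $\rho$ and every axis $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\pm t\ge0$ we have $\D\chi_1=\tilde\beta(p\mp\omega)+O(r^{-1-\epsilon})$ with $\beta\le\tilde\beta\le2\beta$. Since $m\ge0$, \eqref{Qq} gives $Q(\pm\omega)\ge-Cr^{-1-\epsilon}$. So by \eqref{taylor},
\[
2\mathsf a\cdot\D\chi_1\ge\tfrac12\beta|p\mp\omega|^2-C\beta Q-Cr^{-1-\epsilon}.
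\]
Next, $\mathsf a\cdot p=\g^{ik}p_ip_k-\g^{0i}p_i\ge\frac12|p|^2-C\beta^2$, while $|p|^2\ge\frac12-Q$ and $cr^{-1-\epsilon}\le\chi_0'\le1$. Thus $\mathsf a\cdot\D\chi_0\ge cr^{-1-\epsilon}-C\beta Q$. For large $\Lambda$ this yields
\begin{equation}\label{ghost}
2\mathsf a\cdot\D\chi\ge\tfrac12\Lambda G-C_\Lambda\beta Q .
\end{equation}

For (a), add \eqref{taylor} to \eqref{ghost}, and use \eqref{Qq} together with $G(p')\le2G(p)+2\beta|p-p'|^2$. When $Q=0$ and $p'=\D V$, the left side is twice the derivative of $t+\chi-V$ along the future null vector $-(dt-p\cdot dx)^\sharp$. Every future null direction arises in this way, which gives the second claim.

Part (b) follows from \eqref{EL}, \eqref{ghost} and $|F_t|\le C(\beta\sqrt Q+G/\sqrt Q)$.

For (c), put $\theta=\Lambda\tilde\beta$. Up to $O(r^{-1-\epsilon})$, the gradient in question is $(1-\theta)p\pm\theta\omega$. Its square is $(1-\theta)|p|^2+\theta-\theta(1-\theta)|p\mp\omega|^2$, and $|p|^2\le\nu^2+CG$ by \eqref{Qq}. For large $\Lambda$ the last term absorbs the part $C\beta|p\mp\omega|^2$ of $CG$.

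For (d), \eqref{Qq} and \eqref{pr} give $Q+|p\mp\omega|^2\le C\partial_r(r\mp U)+C/r$ where $\pm U\ge0$. Where $\pm U<0$ we have $r\mp U\ge r$. Hence
\[
r^\epsilon(G+\beta\sqrt Q)\le\frac Cr+C\,\frac{Q+|p\mp\omega|^2}{\dl}\le\frac{C'}r+C\sum_\pm\frac{\partial_r(r\mp U)}{1+|r\mp U|}.
\]
The right side has integral at most $C\log R'$ along a ray up to radius $R'$. A ray at angle $\vartheta$ to the axis leaves the cylinder at $R'=\rho/\sin\vartheta$, and so contributes at most $C(\rho/\sin\vartheta)^{n-1-\epsilon/2}$. This is integrable over $\mathbb S^{n-1}$.
\end{proof}

\subsection{Boosted rescalings}

Let $U_j$ be maximal graphs in $\E$ over $\{R\le r<\bar S_j\}$, with $\bar S_j\to\infty$ or $\bar S_j=\infty$. We call the sequence \emph{tame} if it converges in $C^1_{\rm loc}$ to a spacelike graph. Constant sequences are tame. Given unit vectors $e_j$ and numbers $S_j\to\infty$ and $1\le T_j\le3S_j$, we introduce coordinates $X=(s,y)$ by
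\[
z=S_js,\qquad x'=\rho_jy,\qquad\text{where}\quad \rho_j=\sqrt{S_jT_j},\quad \kappa_j=T_j/S_j\to\kappa .
\]
With $v=(z-t)/T_j$ we have $\rho_j^{-2}\eta=2\,ds\,dv-\kappa_jdv^2+dy^2$, so this is a boost followed by a dilation. We write $\nabla$ for the gradient in $X$ and rescale slopes by
\[
P(p)=\big(\kappa_j^{-1}(\nu-p\cdot e_j),\,-\kappa_j^{-1/2}p^\perp\big).
\]
Then
\[
q/\kappa_j=2\nu P_s-\kappa_jP_s^2-|P_y|^2,\qquad \nabla\big[(V-U)/T_j\big]=P(\D U)-P(\D V).
\]

Choose $R_j\to\infty$ so slowly that $R_j^n+\int_{r=R_j}|\A|=o(\rho_j^{n-1})$, which is possible by tameness. We use $\chi$ with $R=R_j$, so that $\chi\to0$ uniformly. The \emph{hole} $\{r<R_j\}$ shrinks to $X=0$ and is omitted from all integrals. We write $o_1$ for a term tending to zero in $L^1_{\rm loc}(dX)$. Lemma \ref{weight}(d) and $Q>0$ give, for $P_j=P(\D U_j)$,
\begin{equation}\label{Pj}
G/\kappa_j=o_1,\qquad 2\nu P_{j,s}\ge\kappa_jP_{j,s}^2+|P_{j,y}|^2-o_1 .
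\end{equation}

\begin{proposition}[\textbf{Comparison}]\label{comp}
Let $U_j$ be tame, with $P_j$ defined and bounded in $L^1$ on a ball. Let $\mathcal O$ be an open subset of this ball with $0\notin\partial\mathcal O$. Let $V_j$ be admissible Lipschitz functions over $\mathcal O$ such that $P(\D V_j)\to P'$ in $L^1(\mathcal O)$. Assume that $\q(P')>0$, and that $\mu=\q(P')^{-1/2}$ and $\B(P')$ are bounded. Put $w_j=(V_j-U_j)/T_j$.

If $\pm\dv\B(P')\ge0$ in distributions and $\pm w_j\le-\delta<0$ near $\partial\mathcal O$, then $(\pm w_j)_+\to0$ in measure on $\mathcal O$.
\end{proposition}

The set $\mathcal O$ may contain the origin.

\begin{proof}
We treat the upper sign; the lower one uses the other half of Lemma \ref{weight}(b). Write $p=\D U_j$ and $e=e_j$.

We first show that $\nabla\chi/T_j=o_1$ along the graph. By \eqref{Pj}, the function $N_j=\kappa_j^{-1}(|\nu-p\cdot e|+|p-e|^2)$ is bounded in $L^1$. From $(p\mp\omega)\cdot e=p\cdot e-1+\frac12|e\mp\omega|^2$ we get
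\[
|\nabla\chi_1|/T_j\le C(\beta N_j+\beta+G/\kappa_j)=o_1 .
\]
Also $|\nabla\chi_0|/T_j\le C\chi_0'/\kappa_j$. Since $1\le2p\cdot e+4|p-e|^2$, we have
\[
0\le\chi_0'/\kappa_j\le2T_j^{-1}\partial_s[\chi_0(U_j)]+4\chi_0'N_j .
\]
The integral of the right side over the ball tends to zero, because $\chi_0$ and $\chi_0'$ tend to zero uniformly.

Next let $\psi_j=\min\{(w_j-\chi/T_j)_+,1\}$ and $\mathcal O_j=\{0<\psi_j<1\}$. Testing $-\dv(e^{-\chi}\A)\ge-C\beta\sqrt Q$ with $\psi_j$ gives, by Lemma \ref{weight}(d) and the choice of $R_j$,
\[
\int_{\mathcal O_j}e^{-\chi}\A\cdot(p-\D V_j+\D\chi)\,dx\le o(T_j\rho_j^{n-1}).
\]
Let $q'=q(\D V_j)_+$. We insert Lemma \ref{weight}(a) and use $q'/(2\sqrt Q)\ge\sqrt{q'}-\sqrt Q/2$. Since $\sqrt{\kappa_j}\,dx=\rho_j^ndX$ and $T_j\le C\rho_j$, and since $Q/\kappa_j$ and $q'/\kappa_j$ are bounded in $L^1$, we obtain
\begin{equation}\label{almost}
\int_{\mathcal O_j}\Big(\sqrt{q'/\kappa_j}-\sqrt{Q/\kappa_j}\Big)dX\le o(1).
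\end{equation}

By dominated convergence, $\sqrt{q'/\kappa_j}\ge\mu^{-1}-o_1$; note that $\mu^{-2}\le2P'_s\in L^1$. By \eqref{Qq} and \eqref{Pj}, $Q/\kappa_j\le\q(P_j)+o_1$. Expanding $\q$ about $P'$ gives
\[
\sqrt{Q/\kappa_j}\le\frac{\mu Q}{2\kappa_j}+\frac1{2\mu}\le\frac1\mu+\B(P')\cdot(P_j-P')-\frac\mu2|P_{j,y}-P'_y|^2+o_1 .
\]
On $\mathcal O_j$ we have $P_j-P'=\nabla\psi_j+o_1$. Hence \eqref{almost} implies
\[
\int_{\mathcal O_j}\frac\mu2|P_{j,y}-P'_y|^2\,dX\le\int_{\mathcal O}\B(P')\cdot\nabla\psi_j\,dX+o(1)\le o(1).
\]
In the last step we used $\dv\B(P')\ge0$, after removing the hole by a cut-off whose gradient is $o_1$. The Cauchy--Schwarz inequality now gives $\nabla_y\psi_j=o_1$. Since $\psi_j$ vanishes near $\partial\mathcal O$, it tends to zero in $L^1$.
\end{proof}

The rescaled height, with constants $c_j$ at our disposal, is
\[
W_j=T_j^{-1}\big[z+2m\arsinh(z/\rho_j)-U_j\big]-c_j .
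\]
Suppose that the segment from $X$ to $\bar X$ lies in $\{1/K\le|X|\le K\}$ and that $|\bar y-y|<K(\bar s-s)$. Then
\begin{equation}\label{HJ}
W_j(X)\le W_j(\bar X)+\frac{|\bar y-y|^2}{2(\bar s-s)}+\frac{C_K}{T_j}.
\end{equation}
To see this, integrate Lemma \ref{weight}(c) along the segment. Its length exceeds $\bar z-z$ by at most $T_j|\bar y-y|^2/(2(\bar s-s))$. On it, $dl\le(1+C\kappa_j)\,dz$ and $|r^{-1}-(z^2+\rho_j^2)^{-1/2}|\le C\rho_j^2(z^2+\rho_j^2)^{-3/2}$. So $\int dl/r$ exceeds the increment of $\arsinh(z/\rho_j)$ by at most $C_K$.

\begin{lemma}\label{affine}
Let $U_j$ be tame with $\bar S_j/S_j\to\infty$, and let $W_j$ be locally bounded on $\R^n\setminus\{0\}$, uniformly in $j$. Then $P_j$ is bounded in $L^1_{\rm loc}(\R^n)$. If moreover $T_j\to\infty$, a subsequence of $W_j$ converges locally uniformly on $\R^n\setminus\{0\}$ to an affine function.
\end{lemma}

\begin{proof}
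We have $P_j=\nabla W_j+(\pi_j,0)$, where $\pi_j=2m\kappa_j^{-1}(r^{-1}-(z^2+\rho_j^2)^{-1/2})$ and $\int|\pi_j|\,ds\le4m|\log|y||/T_j$. So $\int P_{j,s}$ over a box centred at the origin is bounded; the hole contributes $O(R_j^n\rho_j^{1-n})$. The first claim follows from \eqref{Pj}. A subsequence of $W_j$ then converges almost everywhere to some $W$.

Let $T_j\to\infty$, and let $W^\pm(X)$ be the upper and lower limits of $W_j(X_j)$ as $X_j\to X$. We claim that $\mathcal N=\{W^-\le v\le W^+\}$ is an entire achronal graph in the flat metric $2\,ds\,dv-\kappa\,dv^2+dy^2$. If $\kappa>0$ this is clear, because $U_j(S_jx)/S_j$ subconverges to a $1$-Lipschitz function. Let $\kappa=0$. Applying \eqref{HJ} through a point of convergence near the midpoint, we get
\[
W^+(X)\le W^-(\bar X)+\frac{|\bar y-y|^2}{2(\bar s-s)}\qquad\text{for }s<\bar s .
\]
Hence $W$ is bounded near $0$, and $W^\pm$ are its essential upper and lower limits. We use this to define them at $0$. The inequality says that $\mathcal N$ is achronal. It also shows that every timelike line passes from $\{v>W^+\}$ to $\{v<W^-\}$. This proves the claim.

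Let $V$ be smooth with $\q(\nabla V)>0$ on a closed ball in $\{|y|\le K\}$, and set
\[
V_j=z+2m\arsinh\frac{z}{K\rho_j}-T_j(V+c_j).
\]
With $\bar\nu=1+2m(z^2+K^2\rho_j^2)^{-1/2}\le\nu$ we have $q(\D V_j)\ge\bar\nu^2-|\D V_j|^2=\kappa_j(\q(\nabla V)+o(1))$. So $V_j$ is admissible. Also $P(\D V_j)=\nabla V+o_1$ and $w_j=W_j-V+o(1)$. By Proposition \ref{comp}, no spacelike graph with $H>0$ touches $\mathcal N$ from the past, and none with $H<0$ from the future. Lemma \ref{flat} shows that $\mathcal N$ is a hyperplane. Thus $W^+=W^-$ is affine, and the convergence is locally uniform.
\end{proof}

\section{Asymptotics of maximal ends}\label{s5}

\subsection{The defect}

Let $U$ be a maximal graph as in Lemma \ref{weight}. For large $S$ and $S\le|x|,|\bar x|\le KS$,
\begin{equation}\label{delay}
|U(x)-U(\bar x)|\le|x-\bar x|+2m\log S+C_K .
\end{equation}
This follows by integrating Lemma \ref{weight}(c) along the segment. If the segment comes within $\sqrt S$ of the origin, we first bend it at its nearest point to pass at distance $2\sqrt S$, which adds a bounded length. We define
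\[
\T(S,\omega)=2S+2m\log S+C_1-U(S\omega)+U(-S\omega),\qquad \T(S)=\min_\omega\T(S,\omega)=\T(S,e(S)),
\]
with $C_1$ chosen so that $\T\ge1$. Clearly $\T(S)\le2S+O(\log S)$. For $S\le S'\le KS$,
\begin{equation}\label{dir}
\T(S)\le\T(S')+C_K,\qquad S|\omega-\omega'|^2\le C_K\big(\T(S,\omega)+\T(S',\omega')\big).
\end{equation}
The first inequality is Lemma \ref{weight}(c) along two rays. For the second, apply \eqref{delay} to the pairs $(S\omega,-S'\omega')$ and $(S'\omega',-S\omega)$, and use $S+S'-|S\omega+S'\omega'|\ge\frac14S|\omega-\omega'|^2$.

The defect controls the rescaled heights. If $\kappa>0$, the $W_j$ are uniformly Lipschitz. If $\kappa=0$, suppose that for every $K$
\begin{equation}\label{bdd}
\T_j(KS_j)\le C_KT_j,\qquad |e_j(KS_j)-e_j|^2\le C_K\kappa_j .
\end{equation}
The points $\pm KS_je_j(KS_j)$ then have coordinates $X^\pm=\pm(K+o(1),O(1))$, and $W_j(X^+)-W_j(X^-)\le C_K$. Any $X\ne0$ with $|s|<K-1$ can be joined to $X^\pm$ by polygons to which \eqref{HJ} applies. This gives $W_j(X^-)-C\le W_j(X)\le W_j(X^+)+C$. In both cases, $W_j$ is locally bounded off the origin for suitable $c_j$.

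\begin{proposition}\label{doubling}
Let $U_j$ be tame, $\bar S_j/S_j\to\infty$, $T_j=\T_j(S_j)\to\infty$ and $e_j=e_j(S_j)$. Suppose that $\T_j(KS_j)\le C_KT_j$ for every $K$. Then, for suitable $c_j$, $W_j\to s/2$ locally uniformly off the origin. Moreover $\T_j(lS_j)/T_j\to l$, locally uniformly in $l>0$.
\end{proposition}

\begin{proof}
We argue along subsequences. By \eqref{dir}, condition \eqref{bdd} holds. Lemma \ref{affine} gives $W_j\to\alpha_0s+\alpha_1\cdot y$ for suitable $c_j$. If the point $lS_j\omega$ has bounded coordinates $X$, with $s>0$ in the case $\kappa=0$, then
\[
\frac{\T_j(lS_j,\omega)}{T_j}=\frac{2(l-s)}{\kappa_j}+W_j(X)-W_j(-X)+o(1),\qquad \frac{l-s}{\kappa_j}=\frac{|y|^2}{l+s}.
\]
Here the logarithmic terms cancel up to $O(\log T_j)/T_j$. For $l=1$ the left side has its minimum $1$ at $X=(1,0)$. Hence $\alpha_0=\frac12$ and $\alpha_1=0$. For general $l$, the minimizing directions have bounded coordinates by \eqref{dir}. The right side equals $l+(2-\kappa_j)(l-s)/\kappa_j+o(1)$ and $\kappa\le2$, so its minimum tends to $l$.
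\end{proof}

In the rest of this section $M$ is a single maximal graph $U$ over $\{r\ge R\}$.

\subsection{Unbounded defect}

\begin{proposition}\label{sub}
If $\T$ is unbounded, then $U=U_b+c+O(r^{-\alpha})$ with $|b|<1$ and $\alpha>0$, and the expansion can be differentiated twice.
\end{proposition}

\begin{proof}
\emph{Growth of the defect.} Let $\T(S_j)\to\infty$, and let $S_j'$ maximize $\T(S)/S^2$ over $S\ge S_j$. Proposition \ref{doubling} applies at $S_j'$. Its conclusion for $l<1$ contradicts the choice of $S_j'$ unless $S_j'/S_j\to1$. So the proposition also applies at $S_j$. Thus, once $\T(S)$ is large, $\T(lS)/\T(S)$ is close to $l$ for $1\le l\le2$. It follows that $\T\to\infty$, that $\T(2S)/\T(S)\to2$, and that $\T(S)=S^{1-o(1)}$.

\emph{Flatness at every scale.} Let $Y(S)=U(Se(S))+U(-Se(S))$. The limit $s/2$ is odd, so $Y(2S)-Y(S)=o(\T(S))$. Summation gives $Y(S)=o(\T(S))$, and we may take $c_j=0$. In the coordinates $(s,y,v)$ of scale $S$, the hypersurface $M$ therefore converges off the origin to the plane $v=s/2$. This plane is uniformly spacelike, since $\q=1-\kappa/4\ge\frac12$ on it.

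Near compact subsets of the punctured plane, $\varsigma=(r^2-t^2)^{1/2}$ is comparable to $\rho=S^{1-o(1)}$, and $r\le CS$. So $r,\dl\ge S^{1-o(1)}$ there. The boost has norm $S^{o(1)}$, and by \eqref{decay} the rescaled metric differs from the flat one by $S^{-1+o(1)}$ in $C^3$. Lemma \ref{lip} and the Schauder estimates give convergence in $C^{2,1/2}$. By \eqref{dir}, the coordinates at consecutive dyadic scales are comparable, so the rescaled annuli cover a neighbourhood of infinity. Hence $\varsigma\to\infty$ on $M$ and $\varsigma|\mathrm{II}|\to0$, where $\mathrm{II}$ is the second fundamental form with respect to $\eta$.

\emph{A rate.} Let $\mathsf k(\tau)=\tau^{-1/2}+\sup_{\varsigma\ge\tau}\varsigma|\mathrm{II}|$. On large annuli, write $\tau^{-1}M$ as a graph $u$ over its tangent plane at a point with $\varsigma=3\tau$. Then $|\D^2u|\le C\mathsf k(\tau)/|x|$ for $|x|\ge2$, and $u$ solves the flat equation up to an error $o(\tau^{-1/2})$ in $C^{0,1/2}_{\rm loc}$. As $\tau\to\infty$, $u/\mathsf k(\tau)$ subconverges in $C^2_{\rm loc}$ to a harmonic function on $\{|x|>2\}$ whose Hessian is at most $C/|x|$. By expansion in spherical harmonics, its Hessian is at most $C|x|^{-3}$. So for fixed $K$ and large $\tau$,
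\[
\mathsf k(K\tau)\le(CK^{-2}+K^{-1/2})\,\mathsf k(\tau).
\]
Thus $\mathsf k(\tau)\le C\tau^{-\delta}$ for some $\delta>0$, and the $\eta$-normal of $M$ converges in hyperbolic space. This means that $\D U=b+O(r^{-\delta})$ and $\D^2U=O(r^{-1-\delta})$ with $|b|<1$.

\emph{The expansion.} By \eqref{Hb}, $\Delta_b(U-U_b)=O(r^{-1-2\delta}+r^{-2-\min(\delta,\epsilon)})$, and $U-U_b=o(r)$. If $\delta<\frac12$, the Poisson equation gives $U-U_b=O(r^{1-2\delta})$, and the Schauder estimates allow us to double $\delta$. We may assume that no iterate equals $\frac12$. Once $\delta>\frac12$, the same argument gives the claim.
\end{proof}

\subsection{Bounded defect}

Suppose now that $\T$ is bounded and $m>0$, so that $n=3$. By \eqref{dir}, $e(S)$ converges to a unit vector $e$, and $|e(S)-e|\le CS^{-1/2}$. We rescale about $e$ with $T=1$ and $\rho=\sqrt S$. Then \eqref{bdd} holds. The function $z+2m\arsinh(z/\rho)-U_e$ is bounded on $\{\rho\le\varrho\le2\rho\}$ by Lemma \ref{model}. Hence $w=U_e-U$ has uniformly bounded oscillation on these annuli.

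\begin{proposition}[\textbf{Liouville theorem}]\label{liouville}
$\osc_{\rho\le\varrho\le2\rho}w\to0$ as $\rho\to\infty$.
\end{proposition}

\begin{proof}
Let $\rho_j$ realize the upper limit $\vartheta$ of the oscillations. Let $w_j=w-c_j$, in rescaled coordinates, be locally bounded off the origin. By \eqref{DUe}, $P(\D U_e)=\nabla W_*+o_1$. By Lemma \ref{affine} we may therefore assume that $w_j\to w_\infty$ almost everywhere. Lemma \ref{weight}(c) and \eqref{DUe} give, locally off the origin,
\[
w_j(X)\le w_j(\bar X)+C(\bar s-s)+o(1)\qquad\text{if }|\bar y-y|\le\bar s-s .
\]
So the upper and lower limits $w^\pm$ of $w_j$ are the essential upper and lower limits of $w_\infty$.

We apply Proposition \ref{comp} with $V_j=U_e-c_j-\phi(X)$ and $P'=\nabla W_*+\nabla\phi$. By \eqref{DUe}, $V_j$ is admissible if $\phi$ is constant, or if $\nabla\phi$ is small and $0\notin\overline{\mathcal O}$. In these cases,
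\begin{equation}\label{mp}
\dv\B(\nabla W_*+\nabla\phi)\ge0\ \text{ in }\mathcal O,\quad w^+\le\phi\ \text{ on }\partial\mathcal O\quad\Longrightarrow\quad w^+\le\phi\ \text{ in }\mathcal O\setminus\{0\}.
\end{equation}
The reversed statement holds for $w^-$. Take $\phi$ constant and $\mathcal O=\{\varrho<l\}$, and let $l\to\infty$. This gives $\sup w^+-\inf w^-\le\vartheta$. By the choice of $\rho_j$, both extrema are attained in $\{1\le\varrho\le2\}$. Normalize $\max w^+=0$. We show that $w^+\equiv0$.

In each open half-space $\pm s>0$ the equation is smooth and elliptic at $W_*$. Hopf's barrier argument, applied through \eqref{mp}, shows that either $w^+\equiv0$ or $w^+<0$ there. Suppose that $w^+<0$ for $s>0$; the other half-space is symmetric. For $y_0\ne0$ and large $k$, put
\[
\mathcal O=\{|s|<k^{-2},\ |y-y_0|<\tfrac12|y_0|\},\qquad \phi=|y-y_0|^2-k^2(s+k^{-2})^2-ks_+ .
\]
Then $\B(\nabla W_*+\delta\nabla\phi)=\B(\nabla W_*)-\delta\mathsf A\nabla\phi+O(\delta^2)$ in $C^1$ on each side of $s=0$, where $\mathsf A$ is positive definite and smooth on each closed side. For $s\ne0$ we have $-\dv(\mathsf A\nabla\phi)\ge ck^2-Ck$. Across $s=0$, the normal component of $-\mathsf A\nabla\phi$ jumps by at least $ck-C$. Moreover $\phi\ge0$ on $\partial\mathcal O$ except on the face $s=k^{-2}$, where $w^+<0$.

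So \eqref{mp} applies to $\delta\phi$ for large $k$ and small $\delta$, and gives $w^+(0,y_0)\le-\delta k^{-2}$. By upper semicontinuity $w^+<0$ at some points with $s<0$, hence at all of them. Thus $w^+<0$ everywhere, which is a contradiction. Therefore $w^+\equiv0$, and in the same way $w^-$ is constant. Since $w^+(s,y)\le w^-(\bar s,y)+C(\bar s-s)$ for $\bar s>s$, the two constants agree and $\vartheta=0$.
\end{proof}

\begin{proposition}\label{light}
$U=U_e+c+O(\varrho^{-\alpha})$ for some $c\in\R$ and $\alpha>0$. Two such graphs with the same $e$ and $c$ differ by $O(\varrho^{-2})$.
\end{proposition}

\begin{proof}
We work on a fixed rescaled annulus, with $\lambda=1/\rho$, $\sigma=(s^2+\lambda^2)^{1/2}$ and $v=z-t$. Appendix \ref{app} describes the metric $\lambda^2\g=2\,ds\,dv+dy^2+k$. By Lemma \ref{grad}, on $M$ the vector
\[
\Pi=(\partial_sv+\tfrac12k_{ss},\nabla_yv)
\]
is bounded and $SQ\ge c>0$.

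In the coframe $ds$, $dy$, $\theta=dv+\frac12k_{ss}ds$, the metric is $2\,ds\,\theta+dy^2$ up to errors which, by \eqref{k}, are $O(\lambda/\sigma)$ in the $ds^2$ and $ds\,dy$ entries and $O(\lambda)$ in the others. So it stays in a compact set of Lorentzian forms. The first two $v$-derivatives of its coefficients, and of $k_{ss}$, are $O(\lambda^{\epsilon/2})$. The rescaled area integrand $\hat F(X,v,\Pi)$ is a multiple of the Lorentzian norm of $\theta-\Pi\cdot dX$. It is therefore uniformly concave in $\Pi$ on bounded subsets of $\{SQ\ge c/2\}$. Equation \eqref{EL} becomes
\begin{equation}\label{ELs}
\dv\hat F_\Pi=\hat F_v+\tfrac12\hat F_{\Pi_s}\partial_vk_{ss}=O(\lambda^{\epsilon/2}).
\end{equation}

Where $\lambda/\sigma$ is small, $\q(\Pi)\ge c/2$ and $\hat F_\Pi=\B(\Pi)+O(\lambda/\sigma)$. The mean value theorem then gives a bounded, uniformly elliptic symmetric matrix $\mathsf A$ with
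\[
\hat F_\Pi-\B(\nabla W_*)=-\mathsf A(\Pi-\nabla W_*)+O(\lambda/\sigma).
\]
Where $\lambda/\sigma$ is not small, this holds with $\mathsf A$ the identity, because all terms are bounded. Let $k^h=S\,h(\ell,\ell)$, $\ell=\partial_t+\partial_z$, be the contribution of $h$ to $k_{ss}$. By \eqref{DUe}, $\Pi-\nabla W_*=\nabla w+(\frac12k^h,0)+O(\lambda/\sigma)$. To remove $k^h$, fix $\zeta\in C_c^\infty(\R)$ equal to $1$ near $0$, and set
\[
B(z,x')=\tfrac12\,\zeta\big(z/|x'|^2\big)\int_0^zh(\ell,\ell)\big|_M(\bar z,x')\,d\bar z .
\]
By \eqref{k} and the bound on $\nabla_yv$, we have $B=O(\lambda^{\epsilon/3})$ and $\nabla B=(\frac12k^h,0)+O(\lambda^{\epsilon/3})$. Since $\dv\B(\nabla W_*)=0$ and $\|\lambda/\sigma\|_{L^4}\le C\lambda^{1/4}$, we arrive at
\[
\dv\big(\mathsf A\nabla(w+B)+E\big)=E_0,\qquad \|E\|_{L^4}+\|E_0\|_{L^2}\le C\lambda^{\epsilon/3}.
\]

These equations are the rescalings of a single equation on the end, whose weak form carries the factor $\rho^3$ at scale $\rho$. In the coordinates $\xi=(\varrho z,\varrho^2x')$ we have $|\xi|=\varrho^3$, and the Dirichlet form carries the same factor. So the equation is uniformly elliptic in $\xi$. As $w=O(\log\varrho)$, Lemma \ref{linear} proves the first claim.

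Let $u$ be the difference of two graphs with the same $e$ and $c$. Subtract the two equations \eqref{ELs}, interpolating linearly in $(v,\Pi)$; by concavity we stay in $\{SQ\ge c/2\}$. We obtain an equation of the same type for $u$, with
\[
|E|\le C\lambda^{\epsilon/2}|u|,\qquad |E_0|\le C\lambda^{\epsilon/2}(|u|+|\nabla u|).
\]
By the Caccioppoli inequality and Lemma \ref{linear}, a bound $u=O(|\xi|^{-\alpha})$ improves to $u=O(|\xi|^{-\alpha-\epsilon/6})$ as long as $\alpha+\epsilon/6<1$. After finitely many steps, $u=O(|\xi|^{-2/3})=O(\varrho^{-2})$.
\end{proof}

\section{Maximal hypersurfaces of prescribed velocity}\label{s6}

\subsection{Boundary data and a priori estimates}

In this subsection the hypotheses of Theorem \ref{global} hold. Fix a point $\mathrm p$. By \eqref{nohor} we can choose $R\ge R_1$ so that every point with $r\ge R$ outside $I(\mathrm p)=I^+(\mathrm p)\cup I^-(\mathrm p)$ lies in $\E$. For compact $K$,
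\begin{equation}\label{cone}
J^\pm(K)\subset\{\pm t\ge r+2m\log(1+r)-C_K\}.
\end{equation}
To see this, apply Lemma \ref{weight}(a) with $V=\pm(r+2m\log r)$ along a causal curve from $K$, starting from its last entry into $\E\cap\{r>R\}$.

\begin{lemma}\label{nolines}
There is no inextendible achronal null geodesic.
\end{lemma}

\begin{proof}
By Galloway's null splitting theorem \cite[Theorem IV.1]{Ga}, which requires null completeness and the null convergence condition, such a geodesic lies in a smooth, closed, achronal, totally geodesic null hypersurface. By \eqref{nohor} this hypersurface is an entire graph $t=U(x)$. The tidal tensor $\mathrm{Rm}(\cdot,k,\cdot,k)$ of its generator $k=(1,\D U)+o(1)$ vanishes on tangent vectors.

In $|t|\le r/2$ the curvature is that of Schwarzschild up to $o(r^{-3})$. There the tidal tensor has eigenvalues $\pm3mr^{-3}\sin^2\vartheta+o(r^{-3})$, where $\vartheta$ is the angle between $\D U$ and $\omega$. So the tangential gradient of $U$ on large spheres is $o(1)$ wherever $|U|\le r/2$. But by \eqref{cone} applied to the geodesic, $U$ takes values above $r/2$ and below $-r/2$ on every large sphere. Integrating along a great circle gives a contradiction.
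\end{proof}

\begin{proposition}\label{exist}
For every $b$ with $|b|\le1$ there is an entire maximal graph through $\mathrm p$ with $U=b\cdot x+o(r)$.
\end{proposition}

\begin{proof}
\emph{Boundary data.} Enlarge $R$ so that $U_b$ is admissible for $r\ge R$. For large $S$ consider the spheres
\[
\Gamma_\tau=\{r=S,\ t+\chi=U_b+\tau\}.
\]
By \eqref{size} and \eqref{cone}, $\Gamma_0$ misses $J(\mathrm p)$. Let $[\tau_-,\tau_+]\ni0$ be the maximal interval on which $\Gamma_\tau$ misses $I(\mathrm p)$. Then $\Gamma_{\tau_\pm}$ meets $J^\pm(\mathrm p)$.

For $\tau$ in this interval, $\Gamma_\tau$ is acausal. Indeed, a causal curve joining two of its points misses $I(\mathrm p)$. If it met the compact set $\{r\le R\}\setminus I(\mathrm p)$, it would need a time $2S+4m\log S-C$ by \eqref{cone}. This is impossible, since $\osc_{\Gamma_\tau}t\le2S+2m\log S+C$ by \eqref{size}. So the curve stays in $\E\cap\{r>R\}$, where $t+\chi-U_b$ is strictly increasing along it. This is a contradiction.

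The sphere $\Gamma_\tau$ bounds the part of $\partial I^+(\Gamma_\tau)$ over $\overline B_S$, whose domain of dependence is bounded by \eqref{nohor}. By (B1) it bounds a maximal graph over $B_S$. This graph is unique by Lemma \ref{BF}, and so it depends continuously on $\tau$ by (B2). It passes through or above $\mathrm p$ for $\tau=\tau_+$, and through or below $\mathrm p$ for $\tau=\tau_-$. Hence it contains $\mathrm p$ for some $\tau$.

Let $U_j$ and $\tau_j$ be obtained in this way for radii $\bar S_j\to\infty$. By \eqref{nohor}, (B2) and Lemma \ref{nolines}, a subsequence converges smoothly to an entire maximal graph $U$ through $\mathrm p$. In particular it is tame.

\emph{The case $b=e$, $|e|=1$.} Since $U_e(Se)=S+m\log S+O(1)$, we have $\T_j(\bar S_j,e)\le C$. Let $S_j$ maximize $\T_j$ on $[S_0,\bar S_j]$, for a fixed large $S_0$. If $\T_j(S_j)\to\infty$, then $S_j\to\infty$, and $\bar S_j/S_j\to\infty$ by \eqref{dir}. Proposition \ref{doubling} then gives $\T_j(2S_j)>\T_j(S_j)$, which is absurd. So the $\T_j$ are uniformly bounded. Summing \eqref{dir} over dyadic scales gives $|e_j(S)-e|\le CS^{-1/2}$. The limit therefore has bounded defect and direction $e$, and Proposition \ref{light} applies.

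\emph{The case $|b|<1$.} Fix a small $\delta>0$. Let $R'_j\ge R$ be the least radius such that
\[
|\tau_j|\le\delta R_j'\qquad\text{and}\qquad|U_j-b\cdot x|\le\delta r\quad\text{for }R_j'\le r\le\bar S_j .
\]
On the unit ball, $U_j(\bar S_jx)/\bar S_j$ subconverges to a function with boundary values $b\cdot x+\lim\tau_j/\bar S_j$. Proposition \ref{comp}, with $T_j=S_j=\bar S_j$ and $V_j=b\cdot x+\mathrm{const}$, shows that the limit equals this affine function. It vanishes at $0$, so $\tau_j=o(\bar S_j)$ and $R_j'=o(\bar S_j)$.

Suppose that $R_j'\to\infty$. We use barriers like those of \cite{Ba84,Co}. Put $r_b=(r^2-(b\cdot x)^2)^{1/2}$ and $\alpha=\epsilon/2$, so that $\Delta_br_b^{-\alpha}=-\alpha(1-\alpha)r_b^{-2-\alpha}$. By \eqref{Hb}, all vertical translates of $U_b\pm3\delta R_j'^{\,1+\alpha}r_b^{-\alpha}$ have $\pm H<0$ in $\{r\ge R_j',\ |t-b\cdot x|\le\delta r\}$. The maximum principle gives
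\[
|U_j-U_b-\tau_j|\le C+3\delta R_j'^{\,1+\alpha}r_b^{-\alpha}\qquad\text{for }R_j'\le r\le\bar S_j .
\]
By Lemma \ref{affine}, $U_j(R_j'x)/R_j'$ subconverges to a linear function. The last estimate forces this function to be $b\cdot x$, and $\tau_j/R_j'\to0$. This contradicts the minimality of $R_j'$. Hence $|U-b\cdot x|\le\delta r$ near infinity, and $\delta$ was arbitrary.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{graph}, $M$ is a graph in each end, and $\T\to\infty$ if $m=0$. Propositions \ref{sub} and \ref{light} give the expansion, and \eqref{size} shows that it determines $b$ and then $c$. Together with the last statement of Lemma \ref{grad}, this proves (i) and (ii).

Let $M_1,M_2$ have the same velocity in each end, and shifts $c_1\le c_2$. We claim that $d(M_2,\cdot)\to0$ at infinity on $M_1$. If $c_1<c_2$, the distance vanishes far out. If $c_1=c_2$ and $|b|<1$, the claim follows from (ii). If $c_1=c_2$ and $|b|=1$, use the charts of Lemma \ref{grad}, in which $M_2$ is uniformly spacelike. By Proposition \ref{light}, a point of $M_1$ lies at coordinate distance $O(\varrho^{-2})$ from $M_2$. Undoing the rescaling gives $d(M_2,\cdot)=O(\varrho^{-1})$.

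By Lemma \ref{BF}, the distance vanishes identically, so
\begin{equation}\label{order}
M_1\subset J^-(M_2).
\end{equation}
If all the shifts agree, we may exchange $M_1$ and $M_2$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
An entire spacelike graph is acausal, so by \eqref{nohor} it lies in $\E$ outside a compact set. If it is maximal, Proposition \ref{sub} or \ref{light} applies, and $|U|\le r+m\log(1+r)+C$ by \eqref{size}. By \eqref{cone}, every inextendible causal curve then starts below the graph and ends above it. So the graph is a Cauchy hypersurface.

Existence is Proposition \ref{exist}. Two hypersurfaces with the same velocity are ordered by \eqref{order}. By the strong maximum principle they are equal or disjoint, which gives uniqueness. Finally, uniqueness, (B2) and Lemma \ref{nolines} show that the leaf through $\mathrm p$ depends continuously on $\mathrm p$, since a limit trapped between two leaves of velocity $b$ has velocity $b$.
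\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The spacetimes of \cite{LR} are Ricci flat, causally geodesically complete, and uniformly close to $\eta$ in global harmonic coordinates. If they are not flat, then $m>0$ by the positive mass theorem \cite{SY}. Let $Z^I$ denote a product of translations, rotations, boosts and the dilation field. By \cite[Section 2]{Li}, for $t\ge0$ and large $r\ge3t/4$,
\[
|Z^Ih|\le Cr^{-1+\delta}(1+(r-t)_+)^{-\gamma},\qquad |Z^I[h(L,Y)]|\le Cr^{-1-\gamma+\delta}+Cr^{-2+\delta}(1+(t-r)_+),
\]
where $Y\in\{L,\Omega/r\}$, the exponent $\gamma>0$ is fixed, and $\delta$ is small with the data. The same holds for $t\le0$. This implies \eqref{decay} for every $a$.

It remains to check \eqref{nohor}. The global bound $|\g-\eta|\le C(1+|t|)^{-1+\delta}$ shows that $|t-r|\le Cr^\delta$ far out on the future radial null curves issuing from a point of the axis $r=0$. The estimates above then give $dt/dr=1+2m/r+O(r^{-1-\epsilon})$ along these curves. Starting from a point of the axis in $I^+(\mathrm p)$ and integrating proves \eqref{nohor} for the future, and the past is symmetric. The last assertion follows from Theorem \ref{main}(ii) and the Calabi--Bernstein theorem.
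\end{proof}

\appendix
\section{The metric near a light-speed end}\label{app}

Let $U$ be as in Proposition \ref{liouville}. We rescale with $T=1$ and keep $X$ in a compact subset of $\R^3\setminus\{0\}$. Put $\lambda=S^{-1/2}$, $\sigma=(s^2+\lambda^2)^{1/2}$ and $v=z-t$.

\medskip\noindent\textbf{The rescaled metric.}
Proposition \ref{liouville} gives $w=o(\log S)$, so $|v|\le(m+o(1))\log S$ on $M$. We work in the region $|v|\le\frac32m\log S$. There
\[
r\asymp\sigma/\lambda^2,\qquad r-|z|\asymp|y|^2/\sigma,\qquad \dl\ge c/(\sigma\log S).
\]
It follows that $r+2m\log r-|t|\ge\frac12m\log S-C$, so the region lies in $\E$.

Let $\Sy^i$ be the class of functions with $|\partial_s^a\partial_y^b\partial_v^c\phi|\le C\sigma^{i-a+c}$, uniformly in $S$, for $a+b+c\le5$. Note that $\lambda\Sy^i\subset\Sy^{i+1}$. On $\pm t\ge0$, with $\ell=\partial_t+\partial_z$,
\[
\ell=\pm(\omega\cdot e)L+(1\mp\omega\cdot e)\partial_t+\lambda\Sy^{-1}\cdot\Omega/r,\qquad \partial_{x'}=\lambda\Sy^{-1}\cdot(L-\partial_t)+\Sy^0\cdot\Omega/r,
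\]
and $1\mp\omega\cdot e\in\lambda^2\Sy^{-2}$. Since $\partial_s=\lambda^{-2}\ell$, $\partial_y=\lambda^{-1}\partial_{x'}$ and $\partial_v=-\partial_t$, the fields $\sigma\partial_s$, $\partial_y$, $\sigma^{-1}\partial_v$ are combinations of $rL$, $\Omega$, $\sigma^{-1}\partial_t$ with coefficients in $\Sy^0$. We apply \eqref{decay} and absorb powers of $\log S$ into $\lambda^{\epsilon/2}$. This gives $h_{\mu\nu}\in\lambda^{1+\epsilon/2}\Sy^0$ and $h(\ell,\ell),h(\ell,\partial_{x'})\in\lambda^{2+\epsilon/2}\Sy^{-1}$. Therefore $\lambda^2\g=2\,ds\,dv+dy^2+k$, with
\begin{equation}\label{k}
\begin{gathered}
k_{ss}=\frac{4m}{\sqrt{s^2+\lambda^2|y|^2}}+k^h,\qquad k^h\in\lambda^{\epsilon/2}\Sy^{-1},\\
k_{sy}\in\lambda\Sy^{-1},\qquad k_{sv},k_{yy}\in\lambda\Sy^0,\qquad k_{yv},k_{vv}\in\lambda^2\Sy^0 .
\end{gathered}
\end{equation}

\begin{lemma}[\textbf{Gradient estimate}]\label{grad}
For large $S$, each point of $M$ has a chart of uniform size in which $\lambda^2\g$ is uniformly Lipschitz and nondegenerate, $\partial_v$ is bounded, and $M$ is uniformly spacelike. The vector $\Pi=(\partial_sv+\frac12k_{ss},\nabla_yv)$ is bounded on $M$, and $SQ\ge c>0$. The intrinsic distance on $M$ from a fixed point is comparable to $\varrho$, and along the axis the second fundamental form has norm at least $c/\varrho$.
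\end{lemma}

\begin{proof}
It suffices to consider $S_j\to\infty$ and points of $M$ whose coordinates $X$ converge to $(s_0,y_0)$. If $s_0\ne0$, replace $v$ by $v+2m\sgn(s)\log|s|$ plus a constant. By \eqref{k} the metrics converge in $C^3$ to $2\,ds\,dv+dy^2$. By Proposition \ref{liouville}, $M$ converges uniformly to the graph of $W_*$.

If $s_0=0$, then $y_0\ne0$, and we pass to an approximate form of the Rosen coordinates of an impulsive wave. This takes three steps, each of which preserves the classes $\Sy^i$ and loses one derivative.

First let $v_1=v+A$, where
\[
A=\tfrac12\int_0^sk_{ss}\in2m\arsinh\frac{s}{\lambda|y|}+\lambda^{\epsilon/3}\Sy^0 .
\]
Then $A_y\in\Sy^0$, $A_v\in\lambda^{\epsilon/3}\Sy^1$ and $dv=(1+A_v)^{-1}(dv_1-\frac12k_{ss}ds-A_y\,dy)$. By \eqref{k}, the new coefficients satisfy $k'_{ss},k'_{sy}\in\Sy^0$, and all the others lie in $\Sy^1$. For $s\ne0$ we have $k'_{ss}\to0$ and $k'_{sy}\to2m\sgn(s)\,y/|y|^2$.

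Next let $y_1=y+\int_0^sk'_{sy}$. This completes the square: $k''_{ss}=k'_{ss}-|k'_{sy}|^2$ modulo $\Sy^1$, and all the other coefficients lie in $\Sy^1$. Finally let $v_2=v_1+\frac12\int_0^sk''_{ss}$. For small $|s|$ the last two maps are uniformly bi-Lipschitz changes of coordinates. The metric becomes $2\,ds\,dv_2+dy_1^2$ modulo $\Sy^1$, and so it is uniformly Lipschitz.

By Proposition \ref{liouville}, up to additive constants, $v_1\to W_*-2m\sgn(s)\log|y|$ uniformly on $M$. In the new coordinates the limit of $M$ therefore has, at the point in question, the tangent plane
\[
v_2=\Big(\partial_sW_*(0,y_0)-\frac{2m^2}{|y_0|^2}\Big)s=\tfrac12\,\q(\nabla W_*)(0,y_0)\,s .
\]
This plane is spacelike by Lemma \ref{model}.

In both cases we dilate about the given points by factors tending slowly to infinity, and apply Lemma \ref{lip} in a Lorentz frame adapted to the limit plane. The tangent planes of $M$ then converge to that plane. So $M$ is uniformly spacelike, and its area element $J\sqrt{SQ}\,dX$ is bounded below. When $s_0=0$, the gradient of $v_1$ along $M$ is $(1+A_v)\nabla v+(\frac12k_{ss},A_y)$, and it is bounded. Since $A_vk_{ss}=O(1)$, $\Pi$ is bounded as well.

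The rescaled induced metrics are thus uniformly equivalent to $dX^2$, which gives the statement on distances. Near the axis the convergence holds in $C^2$ by the Schauder estimates, and $\partial_s^2W_*\ne0$ there. This gives the lower bound on the second fundamental form.
\end{proof}

\begin{thebibliography}{ChWu}\small
\bibitem[AS]{AS} P.~C. Aichelburg and R.~U. Sexl, On the gravitational field of a massless particle, \emph{Gen. Relativity Gravitation} 2 (1971).
\bibitem[Al]{Al} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, \emph{Invent. Math.} 145 (2001).
\bibitem[Ba84]{Ba84} R. Bartnik, Existence of maximal surfaces in asymptotically flat spacetimes, \emph{Comm. Math. Phys.} 94 (1984).
\bibitem[Ba88]{Ba88} R. Bartnik, Regularity of variational maximal surfaces, \emph{Acta Math.} 161 (1988).
\bibitem[Ba89]{Ba89} R. Bartnik, Some open problems in mathematical relativity, \emph{Proc. Centre Math. Anal. Austral. Nat. Univ.} 19 (1989).
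\bibitem[BCO]{BCO} R. Bartnik, P.~T. Chru\'sciel and N. \'O Murchadha, On maximal surfaces in asymptotically flat space-times, \emph{Comm. Math. Phys.} 130 (1990).
\bibitem[BS]{BS} R. Bartnik and L. Simon, Spacelike hypersurfaces with prescribed boundary values and mean curvature, \emph{Comm. Math. Phys.} 87 (1982).
\bibitem[BH]{BH} M. Bordemann and J. Hoppe, The dynamics of relativistic membranes. Reduction to 2-dimensional fluid dynamics, \emph{Phys. Lett. B} 317 (1993).
\bibitem[BF]{BF} D. Brill and F. Flaherty, Isolated maximal surfaces in spacetime, \emph{Comm. Math. Phys.} 50 (1976).
\bibitem[Ca]{Ca} E. Calabi, Examples of Bernstein problems for some nonlinear equations, \emph{Proc. Sympos. Pure Math.} 15 (1970).
\bibitem[ChWu]{ChWu} B.-L. Chen and R.-B. Wu, On the existence of maximal foliations in general relativity, arXiv:2608.26816.
\bibitem[CY]{CY} S.-Y. Cheng and S.-T. Yau, Maximal space-like hypersurfaces in the Lorentz--Minkowski spaces, \emph{Ann. of Math.} 104 (1976).
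\bibitem[CK]{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.
\bibitem[CW]{CW} P.~T. Chru\'sciel and R.~M. Wald, Maximal hypersurfaces in stationary asymptotically flat spacetimes, \emph{Comm. Math. Phys.} 163 (1994).
\bibitem[Co]{Co} A. Cogo, Entire boosted hypersurfaces of vanishing mean curvature in Schwarzschild spacetime, arXiv:2611.15912.
\bibitem[CS]{CS} J. Corvino and R. Schoen, On the asymptotics for the vacuum Einstein constraint equations, \emph{J. Differential Geom.} 73 (2006).
\bibitem[Ec]{Ec} K. Ecker, Area maximizing hypersurfaces in Minkowski space having an isolated singularity, \emph{Manuscripta Math.} 56 (1986).
\bibitem[Ga]{Ga} G.~J. Galloway, Maximum principles for null hypersurfaces and null splitting theorems, \emph{Ann. Henri Poincar\'e} 1 (2000).
\bibitem[Ge]{Ge} C. Gerhardt, H-surfaces in Lorentzian manifolds, \emph{Comm. Math. Phys.} 89 (1983).
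\bibitem[Hi]{Hi} P. Hintz, Exterior stability of Minkowski space in generalized harmonic gauge, arXiv:2302.13804.
\bibitem[HY]{HY} G. Hong and Y. Yuan, Maximal hypersurfaces over exterior domains, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem[IL]{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990).
\bibitem[Li]{Li} H. Lindblad, On the asymptotic behavior of solutions to the Einstein vacuum equations in wave coordinates, \emph{Comm. Math. Phys.} 353 (2017).
\bibitem[LR]{LR} H. Lindblad and I. Rodnianski, The global stability of Minkowski space-time in harmonic gauge, \emph{Ann. of Math.} 171 (2010).
\bibitem[LSW]{LSW} W. Littman, G. Stampacchia and H.~F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
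\bibitem[Mo]{Mo} J. Moser, On Harnack's theorem for elliptic differential equations, \emph{Comm. Pure Appl. Math.} 14 (1961).
\bibitem[PSW]{PSW} R. Penrose, R.~D. Sorkin and E. Woolgar, A positive mass theorem based on the focusing and retardation of null geodesics, arXiv:gr-qc/9301015.
\bibitem[SY]{SY} R. Schoen and S.-T. Yau, Proof of the positive mass theorem II, \emph{Comm. Math. Phys.} 79 (1981).
\end{thebibliography}

\end{document}
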